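\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm]{geometry}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\stat}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}{\par\medskip\noindent{P r o o f.} }
\newcommand{\step}[1]{\par\smallskip{\sl #1}}
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
\bf\large Convergence of the expansions of K\"ahler--Einstein metrics\\
along a cone singularity
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} The potential of a K\"ahler--Einstein metric with cone angle $2\pi\beta$ along a smooth divisor $\{z=0\}$ is known to have an asymptotic expansion in powers and logarithms of the distance to the divisor. We prove that this expansion converges and contains no logarithms: the potential is an analytic function of $z$, $\bar z$, $|z|^{2\beta}$ and of the coordinates along the divisor. This holds in every dimension, for every $\beta\in(0,1)$ without any arithmetic condition, and more generally for metrics of constant scalar curvature. We also parametrize all germs of such metrics by free analytic data and obtain a rigidity theorem for irrational $\beta$.

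\bigskip
\centerline{\bf Table of contents}
\begin{enumerate}\itemsep0pt
\item Introduction
\item The equations for the potential of a cone metric
\item Majorant lemmas
\item Convergence of a Taylor series satisfying the lifted equation
\item Convergence of the expansion of the potential
\item Germs of cone metrics. Rigidity at irrational angles
\item A remark on divisors with normal crossings
\end{enumerate}

\noindent{\bf Some notations:}
\smallskip

$(z,w)\in\C\times\C^{n-1}$, $n\geqslant2$; $D=\{z=0\}$; $y=({\rm Re}\,w,{\rm Im}\,w)\in\R^d$, $d=2n-2$.

$0<\beta<1$, $\mu=1/\beta-1$, $s=|z|^\beta$, $\vartheta=\arg z$, and $\zeta=z^\beta=se^{{\rm i}\beta\vartheta}$ (a multivalued coordinate).

$\omega_\beta={\rm i}\p\bar\p(|z|^{2\beta}+|w|^2)$ is the flat cone, and $\Delta_\beta=\p_\zeta\p_{\bar\zeta}+\sum\p_{w_j}\p_{\bar w_j}$.

$E=\beta^{-1}|z|^{1-\beta}\p_z$ is a single-valued field that differs from $\p_\zeta$ by a factor of modulus one.

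$\Omega_\varepsilon=\{s<\varepsilon,\ |y|<\varepsilon\}$; $\Pi_r=[0,r]^2$; $P_R\subset\C^d$ is the polydisc of radius $R$ about $0$.

$\p_yu$ and $\p_y^2u$ are the lists of all first and all second $y$-derivatives of $u$. The norm of a list is the largest norm of its entries.

\section{Introduction}

At a regular point, a solution of an analytic elliptic equation is the sum of its Taylor series. At a singular point, elliptic theory usually gives only an asymptotic series with non-integer exponents, and its convergence is a separate question. We answer this question for K\"ahler--Einstein metrics with a cone singularity along a smooth divisor. These are the metrics on which the proofs \cite{CDS}, \cite{Ti} of the Yau--Tian--Donaldson conjecture for Fano manifolds are built.

The case of a curve is classical. Near a conical point, a metric of constant curvature has, up to a factor and in a suitable coordinate, one of the potentials $|z|^{2\beta}$, $\pm\log(1\pm|z|^{2\beta})$. In any other coordinate the potential is therefore a convergent series in $z$, $\bar z$, $|z|^{2\beta}$. The proof uses the developing map, which is not available for Einstein metrics in higher dimension.

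Let $C^\alpha$ be the H\"older space for the distance of $\omega_\beta$, where $0<\alpha<\min(1,\mu)$. Denote by $C^{2,\alpha}$ the space of functions $u$, of class $C^2$ outside $D$, for which
\begin{equation}\label{list}
u,\quad \p_yu,\quad \p_y^2u,\quad u_{\zeta\bar\zeta},\quad Eu,\quad \bar Eu,\quad E\p_yu,\quad \bar E\p_yu
\end{equation}
belong to $C^\alpha$ and the last four vanish on $D$.

\stat{Theorem 1} (S.\,Donaldson \cite[Theorem 1 and \S4]{Do}; see also \cite{GS}). {\it The Green operator $G$ of $\Delta_\beta$ is bounded from the space of $C^\alpha$ functions vanishing outside $\Omega_1$ to $C^{2,\alpha}(\Omega_1)$. One has $\Delta_\beta Gf=f$, and $G\Delta_\beta v=v$ for $v\in C^{2,\alpha}$ with compact support in $\Omega_1$.}
\medskip

By this estimate, $C^{2,\alpha}$ agrees locally with Donaldson's space $C^{2,\alpha,\beta}$.

\stat{Definition.} A smooth K\"ahler metric $\omega$ on $\Omega_\varepsilon\setminus D$ is a {\it cone metric} if $\omega={\rm i}\p\bar\p\varphi$ with a real $\varphi\in C^{2,\alpha}$, and $\omega\geqslant c\,\omega_\beta$ for some $c>0$. Put $F=\log(\omega^n/\omega_\beta^n)$. We call $\omega$ a {\it cscK cone metric} if moreover $S={\rm tr}_\omega{\rm Ric}\,\omega$ is constant outside $D$ and $F\in C^{2,\alpha}$ (cf.\ \cite{KZ}).
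\medskip

If ${\rm Ric}\,\omega=\lambda\omega$ outside $D$, the condition on $F$ is automatic, because $F+\lambda\varphi$ is bounded and pluriharmonic. By \cite{GP}, the definition covers every solution with bounded potentials of ${\rm Ric}\,\omega=\lambda\omega+2\pi(1-\beta)[D]$ on a compact K\"ahler manifold with a smooth divisor $D$. The basic result on the higher regularity of these metrics is the following.

\stat{Theorem 2} (T.\,Jeffres, R.\,Mazzeo, Y.\,Rubinstein \cite{JMR}). {\it A local potential of a K\"ahler--Einstein cone metric on a compact manifold has an asymptotic expansion with smooth coefficients}
\begin{equation}\label{phg}
\varphi\sim\sum_{j,k\geqslant0}\ \sum_{l=0}^{N_{jk}}a_{jkl}(\vartheta,y)\,s^{j+k/\beta}(\log s)^l,\qquad s\to0.
\end{equation}

H.\,Yin and K.\,Zheng \cite{YZ} gave a more precise list of the terms that can occur; it still allows logarithms. The first terms of (\ref{phg}) underlie the recent work of M.\,de Borbon \cite{dB1}, \cite{dB2}. All these results are asymptotic. To our knowledge, the convergence of (\ref{phg}) for $n\geqslant2$ was not known beyond explicit examples. One could even expect small divisors, since for irrational $\beta$ the exponents $j+k/\beta$ come arbitrarily close to the indicial roots $k'/\beta$.
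\medskip

{\bf The main results} of the paper are the next three theorems. Their proofs do not use Theorem~2.

\stat{Theorem 3.} {\it Let $0<\beta<1$ and let $\omega={\rm i}\p\bar\p\varphi$ be a cscK cone metric, for instance a K\"ahler--Einstein one. Put $U=(\varphi,F)$. There is a $\C^2$-valued power series $\Phi(x_1,x_2,x_3,y)$, convergent near the origin of $\C^{3+d}$, such that near the origin of $\C^n$}
\begin{equation}\label{main}
U(z,y)=\Phi\bigl(z,\bar z,|z|^{2\beta},y\bigr).
\end{equation}

\stat{Theorem 4.} {\it Fix $\beta$ and $S$. The series $h(z,y)=\Phi(z,0,0,y)$ depends only on $U$. The map $U\mapsto h$ is a bijection from the set of germs $U$ of cscK cone metrics onto the set of pairs $h=(h_1,h_2)$ of convergent series such that $h(0,y)$ has real coefficients and the matrix $(h_1)_{w\bar w}(0)$ is positive definite. If $S=n\lambda$ and $h_2=-\lambda h_1$, then ${\rm Ric}\,\omega=\lambda\omega$.}

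\stat{Theorem 5.} {\it Let $\beta$ be irrational, and let $\omega$ be a cscK cone metric near a smooth divisor $D$ of a complex manifold. Suppose that the curvature tensor and each of its covariant derivatives are bounded near every point of $D$. Then, in suitable holomorphic coordinates at any point of $D$, the metric has a potential that is a convergent series in $|z|^{2\beta},w,\bar w$. Moreover, a neighbourhood of $D$ is biholomorphic to a neighbourhood of the zero section of its normal bundle.}
\medskip

Relations between bounded curvature and the holomorphic geometry of $D$ were found earlier in \cite{ADL}, \cite{dB1}.

Our starting point is the method of R.\,Gontsov and I.\,Goryuchkina \cite{GG} for functional equations in one variable. They reduce the equation to a special form, assign an independent variable to each generator of the semigroup of exponents, and majorize the resulting Taylor series. We carry this out for our equations in \S\S2--4. Formal series in three such variables also occur in the physics literature on conical Einstein metrics \cite{DM}.

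For a partial differential equation there is a further difficulty. The formal solution contains infinitely many free coefficients, which make up the series $h$, and the recurrence gives no bound for them. We construct $h$ in \S5 by solving a wave equation over each ray $\arg z={\rm const}$. This adapts H.\,Lewy's proof of analyticity \cite{Le}.

\section{The equations for the potential of a cone metric}

\subsection{Reduction to a special form}

Let
$$
M(u)=\begin{pmatrix}u_{\zeta\bar\zeta}&Eu_{\bar w}\\ \bar Eu_w&u_{w\bar w}\end{pmatrix}
$$
be the complex Hessian of $u$ in a unitary frame of $\omega_\beta$. Here $u_{\bar w}$ is a row and $u_w$ is a column. Since ${\rm Ric}\,\omega=-{\rm i}\p\bar\p F$ outside $D$, the pair $U=(\varphi,F)$ satisfies
\begin{equation}\label{system}
{\cal P}(U):=\Bigl(\log\det M(\varphi)-F,\ \ {\rm tr}\bigl(M(\varphi)^{-1}M(F)\bigr)+S\Bigr)=0.
\end{equation}
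Write $JU=(U,\p_y^2U)$.

\stat{Lemma 1.} {\it System \eqref{system} is equivalent to a system
\begin{equation}\label{special}
U_{\zeta\bar\zeta}=A(JU)+B(JU)\bigl[\p_yU_\zeta,\ \p_yU_{\bar\zeta}\bigr],
\end{equation}
where $B(J)[\,\cdot\,,\cdot\,]$ is bilinear, and $A$, $B$ are holomorphic in $J$ wherever $\det\varphi_{w\bar w}\ne0$.}

\pf Put $H=\varphi_{w\bar w}$. Then $\det M(\varphi)=(\varphi_{\zeta\bar\zeta}-\varphi_{\zeta\bar w}H^{-1}\varphi_{w\bar\zeta})\det H$, so the first equation reads
\begin{equation}\label{first}
\varphi_{\zeta\bar\zeta}=\frac{e^F}{\det H}+\varphi_{\zeta\bar w}H^{-1}\varphi_{w\bar\zeta}.
\end{equation}
The trace in (\ref{system}) is the derivative of $\log\det M(\varphi+tF)$ at $t=0$. Computing it from the same factorization, we bring the second equation to the form
\begin{eqnarray*}
F_{\zeta\bar\zeta}&=&-\frac{e^F}{\det H}\bigl(S+{\rm tr}\,H^{-1}F_{w\bar w}\bigr)\\
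&&+\,F_{\zeta\bar w}H^{-1}\varphi_{w\bar\zeta}+\varphi_{\zeta\bar w}H^{-1}F_{w\bar\zeta}-\varphi_{\zeta\bar w}H^{-1}F_{w\bar w}H^{-1}\varphi_{w\bar\zeta}.
\end{eqnarray*}
Both equations are of the required type. \eop

\subsection{Analyticity along the divisor}

The next lemma uses the device of introducing translations as parameters \cite{An}, \cite{EPS}.

\stat{Lemma 2.} {\it There are $r_0,R_0>0$ such that for $s\leqslant r_0$ the germs at $y=0$ of $U(z,\cdot)$, $EU(z,\cdot)$, $\bar EU(z,\cdot)$ extend holomorphically to $P_{R_0}$, and the extensions agree with these functions at real points. As functions of $z$ with values in $H^\infty(P_{R_0})$, they are continuous on $\{s\leqslant r_0\}$ and real analytic for $z\ne0$.}

\pf \step{1. Normalization.} The matrix $M(\varphi)(0)$ is block diagonal and positive. After linear changes of $z$ and of $w$ it is the identity. Replace $\varphi$, $F$, $S$ by $\varepsilon^{-2}\varphi(\varepsilon\zeta,\varepsilon y)$, $F(\varepsilon\zeta,\varepsilon y)$, $\varepsilon^2S$. These operations do not affect the assertion. Now $M(\varphi)-{\rm Id}$ and $M(F)$ are $O(\varepsilon^\alpha)$ in $C^\alpha(\Omega_1)$, and therefore
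\begin{equation}\label{lin}
{\cal P}'(U)(v_1,v_2)=(\Delta_\beta v_1-v_2,\ \Delta_\beta v_2)+O(\varepsilon^\alpha)
\end{equation}
as an operator from $C^{2,\alpha}$ to $C^\alpha$. Decreasing $\alpha$, we may assume that $U\in C^{2,\alpha'}$ with $\alpha'>\alpha$.

\step{2. Translations.} Take a smooth function $\chi$ with compact support in $\Omega_{1/2}$, equal to $1$ on $\Omega_{1/4}$ and independent of $z$ near $D$. For small $\xi\in\R^d$ put
$$
\tau_\xi(z,y)=(z,\ y+\chi(z,y)\xi),\qquad {\cal P}_\xi(V)={\cal P}(V\circ\tau_\xi^{-1})\circ\tau_\xi .
$$
To obtain ${\cal P}_\xi$ from ${\cal P}$, one replaces each of the derivations $X=\p_z,\p_{\bar z},\p_{y_j}$ by
$$
X-\frac{X\chi}{1+\xi\cdot\p_y\chi}\;\xi\cdot\p_y .
$$
The $z$- and $\bar z$-derivatives of $\chi$ vanish near $D$. Hence the entries of the transformed Hessian are linear combinations of the expressions (\ref{list}), with coefficients in $C^\alpha$ that are holomorphic in small $\xi\in\C^d$.

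Let $\chi_1$ be a Lipschitz function with compact support in $\Omega_1$, equal to $1$ on $\Omega_{1/2}$. For $\C^2$-valued $f\in C^\alpha$ vanishing outside $\Omega_1$, put
$$
\Psi(\xi,f)=(1-\chi_1)f+\chi_1{\cal P}_\xi(U+Gf).
$$
This map is holomorphic near $(0,0)$, and $\Psi(0,0)=0$. By (\ref{lin}), its derivative in $f$ at $(0,0)$ differs by $O(\varepsilon^\alpha)$ from the invertible operator $(f_1,f_2)\mapsto(f_1-\chi_1Gf_2,\,f_2)$. Fix a small $\varepsilon$. By the implicit function theorem, the zeros of $\Psi$ near $(0,0)$ form the graph of a holomorphic map $\xi\mapsto f(\xi)$.

For real $\xi$ the function $v_\xi=U\circ\tau_\xi-U$ is supported in $\Omega_{1/2}$, and ${\cal P}_\xi(U+v_\xi)=0$. Thus $\Psi(\xi,\Delta_\beta v_\xi)=0$. Since $\alpha'>\alpha$, we have $v_\xi\to0$ in $C^{2,\alpha}$ as $\xi\to0$. Hence $\Delta_\beta v_\xi=f(\xi)$ and $v_\xi=Gf(\xi)$ for small real $\xi$. In particular,
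$$
U(z,\xi)=U(z,0)+\bigl(Gf(\xi)\bigr)(z,0),\qquad s<1/4 .
$$
The map $\xi\mapsto Gf(\xi)\in C^{2,\alpha}$ is bounded and holomorphic on a polydisc $P_{R_1}$. This proves everything except the analyticity in $z$.

\step{3. Analyticity in $z\ne0$.} Write $U=\sum U_\gamma(z)y^\gamma$, so that $|U_\gamma(z)|\leqslant CR_1^{-|\gamma|}$. Outside $D$, system (\ref{system}) is analytic and elliptic, its principal symbol being triangular. So $U$ is real analytic there \cite{Mo}. Given $z_0\ne0$, all the $U_\gamma$ therefore extend, as functions of ${\rm Re}\,z$ and ${\rm Im}\,z$, to one complex neighbourhood of $z_0$, where $|U_\gamma|\leqslant C_1^{|\gamma|+1}$. Apply the two-constants theorem in each of the two variables. For any $\eta>0$ it gives a smaller complex neighbourhood on which
$$
|U_\gamma|\leqslant\bigl(CR_1^{-|\gamma|}\bigr)^{1-\eta}\bigl(C_1^{|\gamma|+1}\bigr)^\eta\qquad\mbox{for all }\gamma .
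$$
For small $\eta$ this is $O((R_1/2)^{-|\gamma|})$, and the lemma holds with $R_0=R_1/4$. \eop

\section{Majorant lemmas}

In \S\S3, 4 we use only the form of (\ref{special}), and the number of unknowns is arbitrary. We need the majorant of P.\,Lax \cite{La}, which was applied to Goursat problems by C.\,Wagschal \cite{Wa}:
$$
\Theta(X)=\frac1{16}\sum_{k\geqslant0}\frac{X^k}{(k+1)^2},\qquad \Theta^2\ll\Theta,\qquad \Theta\ll4\Theta'.
$$
Here $\ll$ denotes the inequality between all coefficients. The first relation follows from $\sum_{j=0}^k(j+1)^{-2}(k-j+1)^{-2}\leqslant\frac{4\pi^2}3(k+2)^{-2}$, and the second from $(k+2)^2\leqslant4(k+1)^3$.

Let $0<R\leqslant1$, $K\geqslant1$ and $0<r\leqslant1/(4K)$. For $0\leqslant t\leqslant2r$, the coefficient of $y^\gamma$ in $\Theta\bigl(Kt+(y_1+\ldots+y_d)/R\bigr)$ is
$$
\Theta_\gamma(t)=\frac{\Theta^{(|\gamma|)}(Kt)}{\gamma!\,R^{|\gamma|}} .
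$$
It increases with $t$. Its value at $t=0$ and Cauchy's inequality give
\begin{equation}\label{theta}
\frac{R^{-|\gamma|}}{16(|\gamma|+1)^2}\leqslant\Theta_\gamma(t)\leqslant(2d/R)^{|\gamma|}.
\end{equation}

We introduce three spaces of formal series $f=\sum f_\gamma y^\gamma$, each with two integration operators. In every case $\|f\|$ is the least admissible constant $C$.

\begin{itemize}
\item[--] The space $\cal A$: the $f_\gamma(s_1,s_2)$ are continuous on $\Pi_r$, and $|f_\gamma|\leqslant C\,\Theta_\gamma(|s_1-s_2|)$. Here
$$
I_1f=\int_{s_2}^{s_1}f(t,s_2)\,dt,\qquad I_2f=\int_{s_1}^{s_2}f(s_1,t)\,dt .
$$
\item[--] The space $\cal B$: the $f_\gamma$ are continuous on $\Pi_r$, and $|f_\gamma|\leqslant C\,\Theta_\gamma(s_1+s_2)$. Here $I_j$ is integration in $s_j$ from $0$.
\item[--] The space $\cal C$: the $f_\gamma$ are Taylor series in four independent variables $s_1,e_1,s_2,e_2$, and $f_\gamma^\sharp\leqslant C\,\Theta_\gamma(s_1+s_2)$ on $\Pi_r$. The function $f_\gamma^\sharp$ is obtained by replacing the coefficients of $f_\gamma$ by their moduli and substituting $e_j=s_j^\mu$. Here $I_j$ sends $s_j^ke_j^l$ to $s_j^{k+1}e_j^l/(k+1+l\mu)$ and treats the other variables as constants.
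\end{itemize}

For every $\vartheta\in\R$, the substitution
\begin{equation}\label{subst}
e_1=s_1^\mu e^{{\rm i}\vartheta},\qquad e_2=s_2^\mu e^{-{\rm i}\vartheta}
\end{equation}
is a homomorphism ${\cal C}\to{\cal B}$ of norm at most $1$ that commutes with $I_1$, $I_2$ and $\p_y$.

\stat{Lemma 3.} {\it {\rm i)} Each of $\cal A$, $\cal B$, $\cal C$ is a Banach algebra with $\|fg\|\leqslant\|f\|\,\|g\|$ and $\|1\|\leqslant16$.

{\rm ii)} If $|f_\gamma|$ $($in the case of $\cal C$, $f^\sharp_\gamma)$ is at most $C(2R)^{-|\gamma|}$ for all $\gamma$, then $\|f\|\leqslant36\,C$.

{\rm iii)} The operators
\begin{equation}\label{T}
T_0=JI_1I_2,\qquad T_1=\p_yI_2,\qquad T_2=\p_yI_1
\end{equation}
have norms at most $16/(KR^2)$.}

\pf Completeness is standard for such weighted norms. The product inequality follows by differentiating $\Theta^2\ll\Theta$. The bound for $\|1\|$ and assertion ii) follow from (\ref{theta}), since $(k+1)^22^{-k}\leqslant9/4$.

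For iii), let $t$ stand for $|s_1-s_2|$ in $\cal A$ and for $s_1+s_2$ in $\cal B$, $\cal C$. If a coefficient is bounded by $m(t)$, in the sense used for the space in question, then its image under $I_j$ is bounded by $\int_0^tm$. Let $l\leqslant k\leqslant2$. The coefficient of $y^\gamma$ in a $y$-derivative of $f$ of order $l$ is bounded by
$$
\|f\|\,\frac{\Theta^{(|\gamma|+l)}(Kt)}{\gamma!\,R^{|\gamma|+l}}\leqslant\|f\|\,\frac{4^{k-l}\,\Theta^{(|\gamma|+k)}(Kt)}{\gamma!\,R^{|\gamma|+l}} .
$$
After $k$ integrations this is at most $4^{k-l}R^{-l}K^{-k}\|f\|\,\Theta_\gamma(t)$. It remains to take $(k,l)=(2,0)$, $(2,2)$, $(1,1)$. \eop

All the problems below will take the form
\begin{equation}\label{fix}
f=A(g_0+T_0f)+B(g_0+T_0f)\bigl[g_1+T_1f,\ g_2+T_2f\bigr].
\end{equation}

\stat{Lemma 4.} {\it Let $A$, $B$ be holomorphic at a point $J_*$. There is $\varepsilon_0>0$ such that for any $C,L_0>0$ one can find $L\geqslant L_0$ and $\varepsilon_1>0$ with the following property. Consider any commutative Banach algebra with $\|1\|\leqslant16$, and any data $g_j$ and linear operators $T_j$ over it satisfying
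$$
\|g_0-J_*\|<\varepsilon_0,\qquad \|g_1\|,\|g_2\|<C,\qquad \|T_0\|,\|T_1\|,\|T_2\|<\varepsilon_1 .
$$
Then \eqref{fix} has exactly one solution with $\|f\|\leqslant L$. It is the limit of the iterations starting from $f=0$, and it depends holomorphically on the $g_j$ and $T_j$.}

\pf Choose $\varepsilon_0$ so that the Taylor series of $A$ and $B$ at $J_*$ converge absolutely on the polydisc of radius $3\varepsilon_0$. On the set $\|g_0-J_*\|\leqslant2\varepsilon_0$, $\|g_1\|,\|g_2\|\leqslant C+1$, the map $A(g_0)+B(g_0)[g_1,g_2]$ has a bound $L_1$ and a Lipschitz constant $L_2$ that do not depend on the algebra. Put $L=\max(L_0,L_1)$, and choose $\varepsilon_1$ with $\varepsilon_1L\leqslant\min(\varepsilon_0,1)$ and $\varepsilon_1L_2\leqslant1/2$. The right-hand side of (\ref{fix}) is then a contraction of the ball $\|f\|\leqslant L$. The iterations are holomorphic in the data and converge uniformly. \eop

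\section{Convergence of a Taylor series satisfying the lifted equation}

Multiply (\ref{special}) by $\zeta\bar\zeta$ and replace $z$, $\bar z$, $|z|^{2\beta}$ by independent variables $x_1,x_2,x_3$. The operators $\zeta\p_\zeta$ and $\bar\zeta\p_{\bar\zeta}$ become
$$
\delta_1=\beta^{-1}x_1\p_{x_1}+x_3\p_{x_3},\qquad \delta_2=\beta^{-1}x_2\p_{x_2}+x_3\p_{x_3}.
$$
Because $B$ is bilinear, we obtain the {\it lifted equation}
\begin{equation}\label{lifted}
\delta_1\delta_2\Phi=x_3A(J\Phi)+B(J\Phi)\bigl[\p_y\delta_1\Phi,\ \p_y\delta_2\Phi\bigr].
\end{equation}
We shall compare it with the wave equation in two real variables $s_1,s_2$,
\begin{equation}\label{wave}
\p_1\p_2V=A(JV)+B(JV)\bigl[\p_y\p_1V,\ \p_y\p_2V\bigr],\qquad \p_j=\p/\p s_j .
\end{equation}
By a solution of (\ref{wave}) on $\Pi_r$ we mean a series $V=\sum V_\gamma(s_1,s_2)y^\gamma$ that satisfies it formally in $y$, where each $V_\gamma$ is of class $C^1$ and has a continuous mixed derivative.

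\stat{Lemma 5.} {\it Let $h^+(x_1,y)$ and $h^-(x_2,y)$ be convergent series with $h^+(0,y)=h^-(0,y)=:h^0(y)$, and let $A$, $B$ be holomorphic at $J_*=Jh^0(0)$.

{\rm i)} Equation \eqref{lifted} has a unique formal solution $\Phi$ with $\Phi(x_1,0,0,y)=h^+$ and $\Phi(0,x_2,0,y)=h^-$. This solution converges near the origin.

{\rm ii)} Let $V$ be a solution of \eqref{wave} on $\Pi_{r_1}$ such that $|\p_1\p_2V_\gamma|\leqslant C_0^{|\gamma|+1}$ and, for some $\vartheta$,
$$
V(s,0)=h^+(s^{1/\beta}e^{{\rm i}\vartheta},y),\qquad V(0,s)=h^-(s^{1/\beta}e^{-{\rm i}\vartheta},y).
$$
Then $V=\Phi\bigl(s_1^{1/\beta}e^{{\rm i}\vartheta},s_2^{1/\beta}e^{-{\rm i}\vartheta},s_1s_2,y\bigr)$ on $\Pi_r$. For a given equation, $r>0$ depends only on $h^\pm$, $C_0$ and $r_1$.}

\pf \step{1. Recurrence relations for the coefficients.} Write $\Phi=\sum\Phi_{\bf k}(y)x_1^{k_1}x_2^{k_2}x_3^{k_3}$. Equation (\ref{lifted}) expresses
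\begin{equation}\label{divisor}
(k_1/\beta+k_3)(k_2/\beta+k_3)\,\Phi_{\bf k}
\end{equation}
through the coefficients with smaller $|{\bf k}|$. The numerical factor vanishes only when $k_3=k_1k_2=0$, and these coefficients are prescribed by $h^\pm$. This proves uniqueness.

\step{2. The equation in the algebra $\cal C$.} Embed ${\cal O}=\C[[x_1,x_2,x_3,y]]$ in $\C[[s_1,e_1,s_2,e_2,y]]$ by
$$
x_1=s_1e_1,\qquad x_2=s_2e_2,\qquad x_3=s_1s_2 .
$$
Then $\delta_j$ is the restriction of $s_j\p_{s_j}+\mu e_j\p_{e_j}$, and $\delta_jI_jf=s_jf$. We look for a solution
$$
\Phi=\Phi^0+I_1I_2f,\qquad \Phi^0=h^++h^--h^0 .
$$
After division by $s_1s_2$, equation (\ref{lifted}) becomes (\ref{fix}) with the operators (\ref{T}) and the data
$$
g_0=J\Phi^0,\qquad g_1=\beta^{-1}e_1\p_y\p_{x_1}h^+,\qquad g_2=\beta^{-1}e_2\p_y\p_{x_2}h^- .
$$
These series converge, and $g_0-J_*$ has no constant term. By Lemma 3\,ii), for all small $R$ and $r$ we have $\|g_0-J_*\|<\varepsilon_0$ and $\|g_1\|,\|g_2\|<C$, where $C$ and the required smallness do not depend on $K$.

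Fix such an $R$, with $2RC_0\leqslant1$, and take $L$ and $\varepsilon_1$ from Lemma 4 with $L_0=36\,C_0$. (For assertion i) alone, put $C_0=1$.) Next choose $K$ so that $16/(KR^2)<\varepsilon_1$. Finally choose a small $r\leqslant\min(r_1,1/(4K))$. Lemma 4 gives a solution $f$ over $\cal C$ with $\|f\|\leqslant L$.

\step{3. Convergence of the series $\Phi$.} Suppose that an iterate $f$ satisfies $s_1s_2f\in\cal O$. The series $I_1I_2f$, $s_1I_2f$, $s_2I_1f$ contain the same monomials as $s_1s_2f$, so they lie in $\cal O$. So do $s_1g_1$ and $s_2g_2$. By the bilinearity of $B$, the next iterate has the same property. Hence the limit has it too, and $\Phi\in\cal O$.

Every monomial of $I_1I_2f$ is divisible by $s_1s_2$, so $\Phi$ has the prescribed restrictions. Since $\Phi$ has finite norm in $\cal C$, inequality (\ref{theta}) gives for its coefficients
$$
\sum_{\bf k}|\Phi_{{\bf k},\gamma}|\,r^{(k_1+k_2)/\beta+2k_3}\leqslant\|\Phi\|\,(2d/R)^{|\gamma|}.
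$$
Thus $\Phi$ converges.

\step{4. Comparison with $V$.} Put $\tilde f=\p_1\p_2V$. By Lemma 3\,ii), $\|\tilde f\|\leqslant36\,C_0\leqslant L$ in $\cal B$. Moreover,
$$
V=V(s_1,0)+V(0,s_2)-V(0,0)+I_1I_2\tilde f .
$$
Hence $\tilde f$ solves (\ref{fix}) over $\cal B$, with the data obtained from $g_0,g_1,g_2$ by the substitution (\ref{subst}). The image of $f$ under (\ref{subst}) solves the same equation and lies in the same ball. By Lemma 4 the two coincide, which proves ii). \eop

\stat{Remark 1.} The nonzero factors in (\ref{divisor}) are at least $1$, which is why no diophantine condition is needed. A logarithm would be forced by a monomial $x_1^k$ or $x_2^k$ on the right-hand side of (\ref{lifted}). There is none, because that side lies in the ideal generated by $x_3$ and $x_1x_2$.

\section{Convergence of the expansion of the potential}

We now prove Theorem 3. By Lemma 5, the task is to find the data $h^\pm$ that belong to the given solution $U$. Informally, $h^+$ is obtained by sending $\bar z$ to $0$ while $z$ stays fixed.

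\step{1. A Cauchy problem over a ray.} For $\vartheta\in\R$ and $0\leqslant s\leqslant r_0$ put $z=s^{1/\beta}e^{{\rm i}\vartheta}$ and
$$
u(s)=U(z,\cdot),\qquad p(s)=e^{{\rm i}\vartheta}EU(z,\cdot),\qquad q(s)=e^{-{\rm i}\vartheta}\bar EU(z,\cdot).
$$
Thus $p=e^{{\rm i}\beta\vartheta}U_\zeta$, $q=e^{-{\rm i}\beta\vartheta}U_{\bar\zeta}$ and $u'=p+q$. By Lemma 2, these are bounded continuous functions of $(s,\vartheta)$ with values in $H^\infty(P_{R_0})$. They are real analytic for $s>0$ and $2\pi$-periodic in $\vartheta$.

We solve (\ref{wave}) with the conditions
\begin{equation}\label{cauchy}
V=u,\qquad \p_1V=p,\qquad \p_2V=q\qquad\mbox{on the diagonal } s_1=s_2 .
\end{equation}
With the operators $I_j$ of the algebra $\cal A$, set
$$
V=V^0+I_1I_2f,\qquad V^0=u(s_2)+\int_{s_2}^{s_1}p(t)\,dt .
$$
Then $\p_1V=p(s_1)+I_2f$, $\p_2V=q(s_2)+I_1f$ and $\p_1\p_2V=f$. So (\ref{cauchy}) holds, and (\ref{wave}) becomes (\ref{fix}) with the operators (\ref{T}) and the data
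$$
g_0=JV^0,\qquad g_1=\p_yp(s_1),\qquad g_2=\p_yq(s_2).
$$

Let $J_*=JU(0)$. On $\Pi_r\times P_{R_0}$ we have $V^0=U(0,\cdot)+O(r)$. For $R\leqslant R_0/4$, Cauchy's inequalities and Lemma 3\,ii) give $\|g_0-J_*\|=O(R+r)$ and $\|g_1\|,\|g_2\|=O(1)$, uniformly in $K$ and $\vartheta$. Choose $R$ small, then $K$ large, then $r$ small. Lemma 4 now gives a solution $V=V^\vartheta$ on a square $\Pi_r$ that does not depend on $\vartheta$. By uniqueness $V^{\vartheta+2\pi}=V^\vartheta$, and by (\ref{theta})
\begin{equation}\label{bound}
|V^\vartheta_\gamma|+|\p_1\p_2V^\vartheta_\gamma|\leqslant C_0^{|\gamma|+1}\qquad\mbox{on }\Pi_r,\ \mbox{ for all }\vartheta .
\end{equation}

\step{2. The functions $V^\vartheta_\gamma(s_1,s_2)$ are real analytic on $(0,r)^2\times\R$.} For $a,b\in(0,r)$ put
$$
\kappa=(b-a)/r,\qquad \ell(t)=a+\kappa t,\qquad g^\ell(s_1,s_2)=g\bigl(\ell(s_1),\ell(s_2)\bigr).
$$
Since $|\kappa|<1$ and $\Theta_\gamma$ increases, $g\mapsto g^\ell$ is an endomorphism of $\cal A$ of norm at most $1$. Also $(I_jg)^\ell=\kappa I_j(g^\ell)$. Therefore $f^\ell$ is the solution given by Lemma 4 for the data $g_0^\ell,g_1^\ell,g_2^\ell$ and the operators $\kappa^2T_0,\kappa T_1,\kappa T_2$.

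These data, and also $(V^0)^\ell$, involve $u,p,q$ only on the segment between $a$ and $b$, which does not contain $0$. Hence they are real analytic functions of $(a,b,\vartheta)$ with values in $\cal A$. By Lemma 4, so are $f^\ell$ and $V^\ell=(V^0)^\ell+\kappa^2I_1I_2f^\ell$. The value of $V^\ell$ at the corner $(r,0)$ is $V^\vartheta(b,a)$, and the claim follows.

\step{3. A Cauchy--Riemann equation.} Near a point with $z\ne0$ write $U={\bf U}(\zeta,\bar\zeta,y)$, where $\bf U$ is holomorphic. Because $B$ is bilinear, the function
$$
\widetilde V={\bf U}\bigl(s_1e^{{\rm i}\beta\vartheta},\,s_2e^{-{\rm i}\beta\vartheta},\,y\bigr)
$$
satisfies (\ref{wave}) and (\ref{cauchy}) near a point of the diagonal. In view of the identity $(\p_1-\p_2)^2=(\p_1+\p_2)^2-4\p_1\p_2$, these relations determine recursively all derivatives of a solution on the diagonal, as formal series in $y$. By Step 2, each $V_\gamma^\vartheta$ therefore coincides with $\widetilde V_\gamma$ on a nonempty open subset of $(0,r)^2\times\R$. The function $\widetilde V$ is annihilated by $\p_\vartheta-{\rm i}\beta(s_1\p_1-s_2\p_2)$. By analyticity,
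\begin{equation}\label{CR}
\p_\vartheta V^\vartheta={\rm i}\beta\,(s_1\p_1-s_2\p_2)V^\vartheta\qquad\mbox{on }(0,r)^2\times\R .
\end{equation}

\step{4. The data $h^\pm$.} For $0<c<r^2$ consider $V_\gamma^\vartheta(s,c/s)$ as a function of $z=s^{1/\beta}e^{{\rm i}\vartheta}$ on the annulus $c/r<s<r$. It is single-valued by Step 1. By (\ref{CR}) it is annihilated by $\p_\vartheta-{\rm i}\beta s\p_s$, that is, it is holomorphic.

As $c\to0$, these functions stay bounded and converge pointwise to $V_\gamma^\vartheta(s,0)$. The limit is thus a bounded holomorphic function $h_\gamma^+(z)$ on the punctured disc $0<s<r$. It extends to $z=0$ with the value $V_\gamma^\vartheta(0,0)=U_\gamma(0)$. In the same way, starting from $V_\gamma^\vartheta(c/s,s)$, we find that $V_\gamma^\vartheta(0,s)=h_\gamma^-(\bar z)$ with $h^-_\gamma$ holomorphic. By (\ref{bound}), the series $h^\pm=\sum h_\gamma^\pm y^\gamma$ converge near the origin, and $h^\pm(0,y)=U(0,y)$.

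\step{5. End of the proof.} Let $\Phi$ be the convergent series that Lemma 5 assigns to $h^\pm$. By (\ref{bound}), part ii) of that lemma applies to all the $V^\vartheta$ on one and the same smaller square. On the diagonal it says that the two sides of (\ref{main}) have the same Taylor series in $y$ for every small $z$. By Lemma 2, $U$ is the sum of this series in a full neighbourhood of the origin. Theorem 3 is proved. \eop

\stat{Corollary 1.} {\it Let $\varphi$ be a potential of a cscK cone metric.

{\rm i)} It has an expansion \eqref{phg} without logarithms, which converges to $\varphi$ absolutely and uniformly near each point of $D$.

{\rm ii)} The induced metric ${\rm i}\p\bar\p(\varphi|_D)$ is real analytic.

{\rm iii)} If $\beta=k/m$ is rational, then $\varphi(t^m,w)$ is real analytic in $(t,w)$.

{\rm iv)} If two such potentials with the same $\beta$ agree to infinite order at one point of $D$, then they agree near this point.}

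\pf For i), group the terms of (\ref{main}) by powers of $s$ and use the uniqueness of asymptotic expansions. For ii) put $z=0$, and for iii) note that $|t^m|^{2\beta}=(t\bar t\,)^k$. In iv), the difference is a convergent sum of functions that are homogeneous under $(s,y)\mapsto(\varepsilon s,\varepsilon y)$, with degrees increasing to infinity. They all vanish, by induction on the degree. \eop

\section{Germs of cone metrics. Rigidity at irrational angles}

\subsection{The proof of Theorem 4}

Let $\Phi$ be any convergent series satisfying (\ref{main}). For real $y$, the function $\Phi(e^{\sigma/\beta},e^{\tau/\beta},e^{\sigma+\tau},y)$ is holomorphic in $(\sigma,\tau)$ on a product of two left half-planes. It is determined by its values for $\tau=\bar\sigma$, that is, by $U$. Letting ${\rm Re}\,\tau\to-\infty$, we see that $h$ depends only on $U$. Clearly $h(0,y)=U(0,y)$ has the stated properties.

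Since $U$ is real, the series $\Phi^*(x_1,x_2,x_3,y)=\overline{\Phi(\bar x_2,\bar x_1,\bar x_3,\bar y)}$ also satisfies (\ref{main}). Hence the data found in \S5 are
\begin{equation}\label{real}
h^+=h,\qquad h^-(x_2,y)=\overline{h(\bar x_2,\bar y)} .
\end{equation}
By Lemma 5 they determine $U$, so our map is injective.

Conversely, given $h$, let $\Phi$ be the solution of (\ref{lifted}) with the data (\ref{real}), and define $U$ by (\ref{main}). The equations in the proof of Lemma 1 are invariant under complex conjugation. Thus $\Phi^*=\Phi$ by uniqueness, and $U$ is a real solution of (\ref{special}). We have $Ez=s^\mu/\beta$ and $E|z|^{2\beta}=se^{-{\rm i}\vartheta}$. Together with (\ref{special}), this shows that $U\in C^{2,\alpha}$. The matrix $M(\varphi)$ is positive definite near the origin, because $H>0$ and, by (\ref{first}), the Schur complement of $H$ is $e^F/\det H$. So $U$ defines a cscK cone metric.

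Finally, equation (\ref{first}) with $F=-\lambda\varphi$ is itself of the form (\ref{special}). The same construction, applied to it with the datum $h_1$, gives a cone metric with ${\rm Ric}\,\omega=\lambda\omega$. Its pair $(\varphi,-\lambda\varphi)$ has $S=n\lambda$ and the data $(h_1,-\lambda h_1)$. The last assertion now follows from injectivity. \eop

\stat{Example 1.} Let $h_1=\psi_0(y)+\psi_1(y)z$, $h_2=-\lambda h_1$ and $H_0=(\psi_0)_{w\bar w}>0$. The recurrence gives
$$
\varphi=\psi_0+2\,{\rm Re}(\psi_1z)+\frac{e^{-\lambda\psi_0}}{\det H_0}\,|z|^{2\beta}+(\psi_1)_{\bar w}H_0^{-1}(\bar\psi_1)_w\,|z|^2+\ldots,
$$
where the dots stand for the other monomials in $z,\bar z,|z|^{2\beta}$. With Corollary 1\,ii), this shows that a germ of a K\"ahler metric on $D$ is induced by a K\"ahler--Einstein cone metric with prescribed $\beta$ and $\lambda$ if and only if it is real analytic.

\subsection{The proof of Theorem 5}

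\step{1. Normal coordinates.} We imitate Bochner's coordinates \cite{Bo}. By Theorem 3, $\varphi$ is a convergent series in $z,\bar z,\rho=|z|^{2\beta},w,\bar w$. As $\beta$ is irrational, different monomials are different functions $\zeta^aw^{\bf l}\,\bar\zeta^b\bar w^{\bf m}$, and the series is unique.

Subtract from $\varphi$ its holomorphic and antiholomorphic terms. By a linear change, make the coefficient of $\rho$ equal to $1$ and $\varphi_{w\bar w}(0)$ equal to the identity. Modulo the ideal ${\mathfrak a}=(\bar z)+(\rho,\bar w)^2$ we then have
$$
\varphi\equiv\rho\,\psi_0(z,w)+\sum\bar w_j\psi_j(z,w),\qquad \psi_0(0)=1,\quad \psi_j(0,w)=w_j+O(|w|^2).
$$
Take $z\psi_0^{1/\beta},\psi_1,\ldots,\psi_{n-1}$ as new coordinates. This change replaces $\rho$ by $\rho|\psi_0|^2$, and it preserves both our class of series and the ideal $\mathfrak a$. In the new coordinates $\varphi-\rho-|w|^2\in\mathfrak a$. Being real, this series also lies in $\bar{\mathfrak a}$. So in each of its monomials neither $\zeta^aw^{\bf l}$ nor $\bar\zeta^b\bar w^{\bf m}$ is an affine function.

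\step{2. The monomials containing $z$ or $\bar z$ are absent.} Let $\varphi^0$ be the sum of the monomials in $\rho,w,\bar w$ alone. It is the potential of a metric that is smooth in $(\zeta,w)$, including $\zeta=0$. Suppose that $\varphi\ne\varphi^0$. Let $\psi\ne0$ be the homogeneous part of $\varphi-\varphi^0$ of the lowest degree $\nu$ with respect to dilations of $(\zeta,w)$. The number $\nu$ is irrational.

Put $\varphi_\varepsilon=\varepsilon^{-2}\varphi(\varepsilon\zeta,\varepsilon w)$, and define $\varphi^0_\varepsilon$ similarly. Locally on $\{\zeta\ne0\}$, with all derivatives,
$$
\varphi^0_\varepsilon\to|\zeta|^2+|w|^2,\qquad \varphi_\varepsilon=\varphi_\varepsilon^0+\varepsilon^{\nu-2}(\psi+o(1)).
$$
Linearizing the curvature at the flat metric, we get in the coordinates $(\zeta,w)$
$$
\nabla^kR_{i\bar jl\bar m}(\varphi_\varepsilon)-\nabla^kR_{i\bar jl\bar m}(\varphi^0_\varepsilon)=-\varepsilon^{\nu-2}\bigl(\p^k\psi_{i\bar jl\bar m}+o(1)\bigr),
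$$
where $\p^k$ denotes all partial derivatives of order $k$. Both terms on the left are $O(\varepsilon^{k+2})$. Taking $k>\nu-4$, we conclude that the $\psi_{i\bar jl\bar m}$ are polynomials. They are homogeneous of irrational degree, so they vanish.

On the other hand, by Step 1 each monomial of $\psi$ has a nonzero derivative of this type, and different monomials cannot cancel. This contradiction proves that $\varphi=\varphi^0$.

\step{3. The transition functions.} Let $(z,w)$ and $(z',w')$ be two charts as in Step 2, and put $X=z\p_z-z'\p_{z'}$. The imaginary part $Y$ of $X$ is a Killing field, and $X=O(z^2)\p_z+O(z)\p_w$. The metric is smooth in $(\zeta,w)$ and $1/\beta>1$, so $Y$ and $\nabla Y$ tend to $0$ at $D$.

Along a radial segment ending on $D$, the pair $(Y,\nabla Y)$ satisfies the linear Killing transport equation, whose coefficients are bounded. Hence $X=0$ near $D$. This means that $z\p_zz'=z'$ and $\p_zw'=0$, that is, $z'=z\,c(w)$ and $w'=w'(w)$. These are the transition functions of the normal bundle, so the charts glue to the required biholomorphism. \eop

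\section{A remark on divisors with normal crossings}

Theorem 3 is local, so it applies at all smooth points of a divisor with normal crossings. We make no claim of convergence at the crossings themselves. There the literal analogue of (\ref{main}) meets a formal obstruction.

Let $n=2$, let $\beta_1,\beta_2$ be irrational, and put $\rho_j=|z_j|^{2\beta_j}$. Suppose that a power series $\varphi=\rho_1+\rho_2+\ldots$ in the six quantities $z_j,\bar z_j,\rho_j$ satisfies the K\"ahler--Einstein equation
$$
\det\bigl(z_j\bar z_k\,\varphi_{z_j\bar z_k}\bigr)=\beta_1^2\beta_2^2\,\rho_1\rho_2\,e^{-\lambda\varphi}.
$$
Denote by $c_{jk}$ its coefficient of $z_j\bar z_k$. Comparing the coefficients of $z_1\bar z_1\rho_2$ gives $c_{11}=0$. Comparing those of $z_1\bar z_1z_2\bar z_2$ gives $c_{11}c_{22}=|c_{12}|^2$. Thus $c_{12}=0$, although ${\rm Re}(z_1\bar z_2)$ is harmonic on the flat model. An expansion that contains this term must involve functions other than these monomials.

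\end{document}
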